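\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{fact}{}[section]
\newcommand{\ot}{\otimes}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\bS}{\mathbf S}
\newcommand{\bV}{\mathbf V}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Rel}{Rel}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\GK}{GKdim}

\begin{document}
\title{The homological determinant and the centre of elliptic algebras}
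\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}
A linear map between two vector spaces of dimension $r$ induces a map between their $r$-th exterior powers, and this is its determinant. Replace the two spaces by stable bundles $\cA,\cB$ of rank $r$ on an elliptic curve, with $c=\deg\cB-\deg\cA>0$. Then $\Hom(\cA,\cB)$ has dimension $n=rc$, and the determinant of a homomorphism is a section of a line bundle of degree $c$. Its coordinates are $c$ polynomials of degree $r$ in $n$ variables.

For a quantum group, the top exterior power is replaced by the homology of a Koszul complex, following Manin \cite{Ma}. For Hecke symmetries this homology was studied in \cite{Gu,LyS}, and Hai \cite{Hai} showed that in an algebraic family it is one-dimensional for a dense set of values of $q$. The resulting element is called the homological determinant.

Type $A$ also has elliptic $R$-matrices, found by Belavin \cite{Be}. Their quantum symmetric algebras are the elliptic algebras $Q_{n,k}(\mathsf E,\tau)$ of Feigin and Odesskii \cite{OF}. Here $n>k\geq1$ are coprime and $\tau$ is a point of a complex elliptic curve $\mathsf E$; the case $k=1$ gives the Sklyanin algebras. Put $c=\gcd(n,k+1)$. Feigin and Odesskii state that for generic $(\mathsf E,\tau)$ the centre is a polynomial ring in $c$ elements of degree $n/c$, and it is conjectured that this holds whenever $\tau$ has infinite order \cite[\S3]{Od}. The conjecture is known for $n=3$ \cite{ATV}, for $n=4$ \cite{Sk,LeS}, and in the commutative case $k=n-1$. We know of no proof in any other case, even for $k=1$, where the central elements have been written down \cite{Od}. Semicontinuity from the Poisson limit \cite{FO} cannot settle it, since it leaves countably many unidentified values of $\tau$.

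In this paper we prove the conjecture in full, and somewhat more (Theorem \ref{main}).
\begin{quote}\em
Let $\tau$ have infinite order. The centre of $Q_{n,k}(\mathsf E,\tau)$ is the polynomial ring on the $c$ coordinates of a homological determinant of degree $n/c$. Every non-zero two-sided ideal contains a non-zero central element.
\end{quote}

The plan is as follows. A Fourier--Mukai transform presents $Q_{n,k}$ as a quantum space of homomorphisms $T:\cA\to\cB$ as above. The Koszul complexes of $\cA$ and $\cB$ then give a central determinant (\S\ref{sdet}). On a module where this determinant acts by scalars, the kernel of $T$ at one of its zeros is a new module, on which that zero has moved. Iteration produces spaces of linear maps which do not depend on the module, and by the Riemann--Roch theorem they are almost invariant under the algebra (\S\ref{strans}). This forces every central element to be a function of the determinant (\S\ref{scentre}).

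Sections \ref{sR}--\ref{sfin} are preparatory. They show that $Q_{n,k}$ is a noetherian domain and a maximal order. For $k=1$ this goes back to Tate and Van den Bergh \cite{TV}, and the use of linear modules and of reduction to finite fields follows \cite{ATV,TV}. We use the Hilbert series computed by Chirvasitu, Kanda and Smith \cite{CKS}, who also proved the Koszul property for $\tau$ of infinite order. The description of Belavin's matrix by vector bundles is that of \cite{Po,BK}. Fusion, and quantum determinants for one elliptic $R$-matrix, are classical \cite{Sk,Ch}. The functors of \S\ref{strans} are modelled on translation functors for Lie algebras.

\section{Elliptic $R$-matrices and the associated algebras}\label{sR}
Let $E$ be an elliptic curve over an algebraically closed field $K$. Residues are taken with respect to a fixed invariant differential. Fix $\tau\in E$ with $2\tau\neq0$, and put $\cP_\tau=\cO([\tau]-[0])$ and $x_m=m\tau$. We write $\cV_x$ for the fibre of a bundle at $x$. The \emph{type} of a bundle is the pair (rank, degree).

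We use the standard facts on stable bundles \cite{At}. They are the bundles with only scalar endomorphisms. Their types are the coprime pairs, and there is exactly one of each such type with a given determinant. For non-isomorphic stable $\cV,\cW$, the dimension of $\Hom(\cV,\cW)$ is the larger of $0$ and $\chi(\cV,\cW)=\rk\cV\deg\cW-\rk\cW\deg\cV$.

Let $\cV$ be stable of type $(n,\delta)$, $n\geq2$. Define $(n',\delta')$ by $0<n'<n$ and $n'\delta-n\delta'=1$, and put $(n'',\delta'')=(n-n',\delta-\delta')$.

\begin{fact}\label{farey}
Every stable $\cV'$ of type $(n',\delta')$, and likewise every stable $\cV''$ of type $(n'',\delta'')$, occurs in an exact sequence of stable bundles
$$0\to\cV'\xrightarrow{i}\cV\xrightarrow{p}\cV''\to0,$$
and $i,p$ span $\Hom(\cV',\cV)$, $\Hom(\cV,\cV'')$.
\end{fact}
\begin{proof}
Both $\Hom$ spaces are one-dimensional. Let $i\neq0$. The types of its image and of the saturation of the image have the form $a(n',\delta')+b(n,\delta)$ with integers $a,b$. Stability gives $a>0$ and $b\geq0$. The rank is at most $n'$, so $(a,b)=(1,0)$ and $\cV'$ is a subbundle. In the same way a quotient bundle of $\cV/\cV'$ of slope at most $\delta''/n''$ has rank at least $n''$. So $\cV/\cV'$ is stable. Its determinant varies freely with that of $\cV'$.
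\end{proof}

Let $\cV,\cW$ be non-isomorphic stable bundles of the same type. Then $\cV^*\ot\cW$ has no cohomology. Hence there is a unique rational section on $E\times E$,
$$R(x,y)=R_{\cV,\cW}(x,y):\cV_x\ot\cW_y\longrightarrow\cV_y\ot\cW_x,$$
whose only singularity is a simple pole along $x=y$, with residue (in $x$) the identity. We call it the \emph{$R$-matrix}. It is compatible with translations of $E$ and with tensoring both bundles by one line bundle.

Suppose now that $\det\cW\cong\det\cV\ot\cP_\tau$. In rank one, $R$ vanishes exactly along $x=y+\tau$. In that case put $h(x,y)=R(y,x)R(x,y)$. This is a symmetric function with simple zeros along $x-y=\pm\tau$ and a double pole along $x=y$.

\begin{fact}\label{key}
Take sequences as in \ref{farey} for $\cV$ and for $\cW$.
\begin{enumerate}
\item If $\cV''\cong\cW''$, then $i\ot i$ intertwines $R_{\cV',\cW'}$ and $R$.
\item If $\cV'\cong\cW'$, then $p\ot p$ intertwines $R$ and $R_{\cV'',\cW''}$. Moreover, for $x\neq y$, the map $(p\ot1)R(x,y)$ sends $\cV'_x\ot\cW_y$ onto $\cV''_y\ot\cW'_x$.
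\end{enumerate}
\end{fact}
\begin{proof}
The section $(p\ot1)R(i\ot1)$ has no residue. It therefore equals $\gamma\,j\ot q$, where $\gamma\in K$ and $j,q$ span $\Hom(\cV',\cW)$, $\Hom(\cW,\cV'')$.

In case (1) we have $qi=0$. So the regular section $R(i\ot i)-(i\ot i)R_{\cV',\cW'}$ is killed by $p\ot 1$, and lies in $\Hom(\cV',\cW)\ot\Hom(\cW',\cV')=0$. In case (2) we have $pj=0$. So the regular section $(p\ot p)R-R_{\cV'',\cW''}(p\ot p)$ lies in $\Hom(\cV'',\cW'')\ot\Hom(\cW,\cV'')=0$.

For the last assertion we need $\gamma\neq0$. Otherwise $(p\ot1)R$ factors through $\cV''_x\ot\cW_y$. Then every $\alpha\in\Hom(\cV''_y,\cW_y)$ is the residue of a map $\cV''\to\cW(y)$. The residue theorem gives $\operatorname{tr}(q_y\alpha)=0$ for all $\alpha$, which is absurd.
\end{proof}

\noindent{\sc Definition.} A \emph{chain} $\bV$ is a sequence $(\cV_m)_{m\in\Z}$ of stable bundles of one type with $\det\cV_{m+1}\cong\det\cV_m\ot\cP_\tau$. A \emph{morphism} of chains is a sequence of bundle maps intertwining the $R$-matrices of consecutive terms.

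\smallskip
By \ref{key}, every chain of type $(n',\delta')$ embeds in $\bV$, and $\bV$ maps onto every chain of type $(n'',\delta'')$. The words \emph{subchain} and \emph{quotient chain} will always refer to these two types. In a tensor product of fibres of consecutive terms, $R_1,R_2,\dots$ denote the $R$-matrices acting on neighbouring factors. They permute the points and leave the bundles in place.

\begin{fact}\label{ybe}
In any chain, $R(y,x)R(x,y)=h(x,y)$ and
$$R_1(y,z)R_2(x,z)R_1(x,y)=R_2(x,y)R_1(x,z)R_2(y,z).$$
\end{fact}
\begin{proof}
In a local coordinate $t$ write $R=a(y)/(t(x)-t(y))+b(x,y)$, with $a$ scalar and $b$ regular. The contributions of $b$ to the polar part of $R(y,x)R(x,y)$ cancel. So $R(y,x)R(x,y)-h(x,y)$ is regular, hence a constant scalar. It is zero on a chain of line subbundles, which exists by repeated use of \ref{key}(1).

Fix $y\ne z$. The two sides of the second identity have the same residue at $x=y$, and by the first identity also at $x=z$. Their difference is regular in $x$, and vanishes because $\Hom(\cV_m,\cV_{m+2})=0$.
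\end{proof}

Put $V_m=(\cV_m)_{x_m}$ and $\Rel_m=\im R(x_{m+1},x_m)\subset V_m\ot V_{m+1}$. Let $S_{m,d}$ be the quotient of $V_m\ot\dots\ot V_{m+d-1}$ by these relations. Concatenation makes $\bS=\bigoplus S_{m,d}$ an algebra, on which morphisms of chains induce homomorphisms.

Now choose $L\in\Pic^0E$ with $L^n\cong\cP_\tau$ and take $\cV_m=\cV\ot L^m$. Let $t_\tau$ be the translation by $\tau$, and put $\Theta=t_\tau^*(-)\ot L^{\delta-1}$. Comparing determinants gives $\Theta\cV_{m+1}\cong\cV_m$. This identifies all $V_m$ with $V=V_0$, uniquely up to scalars, and all $\Rel_m$ with $\Rel_0$. We obtain a quadratic algebra
$$S=T(V)/(\Rel_0),\qquad S_d\cong S_{m,d}.$$

\noindent{\sc Example.} Let $\Gamma=\Z+\Z\eta$, $\mathsf E=\C/\Gamma$ and $e(z)=\exp(2\pi\sqrt{-1}z)$. The theta functions $\theta_i$, $i\in\Z/n$, of \cite{CKS} have simple zeros at $-\frac in\eta+\frac1n\Z+\Z\eta$, and
$$\theta_i(z+\tfrac1n)=e(\tfrac in)\theta_i(z),\qquad\theta_i(z+\tfrac\eta n)=\text{const}\cdot e(-z)\theta_{i+1}(z).$$
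For a space $V$ with basis $v_i$, $i\in\Z/n$, put
$$\rho(z)(v_i\ot v_j)=\sum_{s\in\Z/n}\frac{\theta_{j-i+s(k-1)}(\tau-z)}{\theta_{j-i-s}(-z)\theta_{ks}(\tau)}\,v_{j-s}\ot v_{i+s}.$$
By definition $Q_{n,k}(\mathsf E,\tau)=T(V)/(\im\rho(\tau))$. Let $\alpha v_i=e(-ki/n)v_i$ and $\beta v_i=v_{i+1}$. Then $\rho$ commutes with $\alpha\ot\alpha$ and $\beta\ot\beta$, has simple poles on $\frac1n\Gamma$ with scalar residue at $0$, and
$$\rho(z+\tfrac1n)=(1\ot\alpha)\rho(z)(\alpha^{-1}\ot1),\qquad\rho(z-\tfrac\eta n)=e(-\tau)(1\ot\beta)\rho(z)(\beta^{-1}\ot1).$$
On $E=\C/\frac1n\Gamma$ let $\cV$ and $L$ have the multipliers $(\alpha,e(-kx)\beta)$ and $(1,e(-\tau))$ for the periods $(\frac1n,-\frac\eta n)$. The bundle $\cV^*\ot\cV$ is a sum of $n^2$ distinct line bundles of degree $0$, so $\cV$ is stable, of type $(n,-k)$. Also $L^n\cong\cP_\tau$. The formulas above say that $\rho(x-y)$ is a multiple of $R(x,y)$, and $\Theta\cV_{m+1}$ has the same multipliers as $\cV_m$. Hence
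$$S=Q_{n,k}(\mathsf E,\tau),\qquad\delta=-k.$$
Up to tensoring $\cV$ with a line bundle, all data $(E,\cV,L)$ over $\C$ with $n\geq2$ arise in this way.

\smallskip
We shall twice use the following remark on regular families of operators $A(t),B(t)$:
\begin{equation}\label{mf}
AB=BA=t\cdot(\text{scalar unit})\quad\Longrightarrow\quad\Ker A(0)=\im B(0).
\end{equation}
Indeed, if $A(t)v=tw(t)$, then $v$ is a multiple of $B(0)w(0)$.

Consider the product of $R$-matrices which moves a point $z$ to the right,
$$\Pi(z)=R_d(z,x_d)\cdots R_1(z,x_1):\quad(z,x_1,\dots,x_d)\rightsquigarrow(x_1,\dots,x_d,z).$$
By \ref{ybe} it respects the relations. So it induces a map $(\cV_0)_z\ot S_{1,d}\to\tilde S\ot(\cV_d)_z$, where $\tilde S$ is formed like $S_{1,d}$ from the bundles $\cV_0,\dots,\cV_{d-1}$.

\begin{fact}\label{fusion}
Let $x_1,\dots,x_d$ be distinct and $x_0\neq x_{d+1}$. The induced map $\Pi(z)$ has a pole only at $x_1$, and $\Ker\Pi(x_0)$ lies in the kernel of the multiplication $V_0\ot S_{1,d}\to S_{0,d+1}$.
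\end{fact}
\begin{proof}
In the residue at $x_j$, $j\geq2$, the factor $R_{j-1}(x_j,x_{j-1})$ produces a relation which the later factors do not touch. So this residue induces zero. Likewise the map $\Pi'(z)$ induced by $R_1(x_1,z)\cdots R_d(x_d,z)$ has a pole only at $x_d$. Both $\Pi\Pi'$ and $\Pi'\Pi$ equal $\prod_j h(z,x_j)$, whose divisor is
\begin{equation}\label{div}
[x_0]+[x_{d+1}]-[x_1]-[x_d].
\end{equation}
Let $u$ be an equation of the divisor $[x_d]$ near $x_0$. By \eqref{mf}, $\Ker\Pi(x_0)=\im(u\Pi')(x_0)$. The last factor of this operator is $R_1(x_1,x_0)$, whose image consists of relations.
\end{proof}

Let $G_d$ be the product of $R$-matrices which reverses the order of $x_0,\dots,x_{d-1}$. Then $G_{d+1}=(G_d\ot1)\Pi(x_0)$. If $\tau$ has infinite order, \ref{fusion} and induction show that $\Ker G_d$ consists of relations. Thus
\begin{equation}\label{rankG}
\rk G_d\geq\dim S_{0,d}.
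\end{equation}

\section{The Koszul complex}
Let $\bV'$ be a subchain of $\bV$, and fix $m$. Let $\bV''$ be the quotient chain with $\cV''_m=\cV_m/\cV'_m$. We denote their algebras by $\bS'$ and $\bS''$. Put $J_l=\Ker(V_l\to V''_l)$. By \ref{key}(2), $\bS''$ is the quotient of $\bS$ by the ideal generated by the $J_l$, and
$$V_l\ot J_{l+1}\subset\Rel_l+J_l\ot V_{l+1}.$$
Thus a factor from some $J_l$ can be moved to the left end of a product. Since $J_m=V'_m$, we get
\begin{equation}\label{quot}
S_{m,d}/V'_mS_{m+1,d-1}\cong S''_{m,d}.
\end{equation}
For every $m$ and $d$ choose a complement $U_{m,d}$ to $V'_mS_{m+1,d-1}$ in $S_{m,d}$. Multiplication then gives a surjection
\begin{equation}\label{surj}
\bigoplus_iS'_{m,i}\ot U_{m+i,d-i}\longrightarrow S_{m,d}.
\end{equation}

\begin{fact}\label{koszul}
We have $\dim S_{m,d}\leq\binom{n+d-1}{d}$. If equality always holds, then $S$ is Koszul of global dimension $n$.
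\end{fact}
\begin{proof}
The bound follows from \eqref{quot} and \eqref{surj} by induction on $n$. Assume equality. Let $K_m$ be the simple quotient of the projective right module $P_m=\bigoplus_dS_{m,d}$. We show by induction that $K_m$ has a linear resolution of length $n$, that is, one whose $i$-th term is a finite sum of copies of $P_{m+i}$. For $n=1$ this is clear.

For $n\geq2$, the map \eqref{surj} is bijective for every subchain. So $\bS$ is a projective left $\bS'$-module, and equality holds for all subchains and quotient chains. Fix a quotient chain. Given $l$, choose the subchain with $V'_l=J_l$ and induce the resolution of $K_l$ from $\bS'$ to $\bS$. By \eqref{quot} this is a linear resolution of length $n'$ of $P''_l$. On the other hand $K_m$ has a linear resolution of length $n''$ by the modules $P''_l$. Hence $\Tor_i^{\bS}(K_m,K_l)=0$ unless $l=m+i$ and $i\leq n$.
\end{proof}

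Let $\Lambda^j\subset V^{\ot j}$ be the intersection of the $j-1$ spaces of relations. Its dual is the $j$-th component of the quadratic dual $S^!$. The analogue for $S$ of the Koszul complex of \cite{Hai} has the terms $\Lambda^{j*}\ot S_l$, and its differential is multiplication by the canonical element of $V^*\ot V$. When $S$ is Koszul, its homology is $\Ext_S(K,S)$. We compute it in the next section.

\section{Reduction to $\tau$ of finite order}\label{sfin}
Let $\tau$ have finite order $\ell$. All chains may then be indexed by $\Z/\ell$, and we do so. A \emph{line} in $\bV$ is a chain of rank one obtained by taking subchains repeatedly.

\begin{fact}\label{comm}
Let $u_m\in V_m$ span the fibres of a line. Then $vu_1\cdots u_\ell=u_0\cdots u_{\ell-1}v$ for all $v\in V_0=V_\ell$.
\end{fact}
\begin{proof}
Apply \ref{fusion} with $d=\ell$. The residue of $\Pi(z)(v\ot u_1\cdots u_\ell)$ at $x_1$ is computed inside the line. It vanishes, because $R(x_1,x_\ell)=0$ in rank one. As $\cV_0=\cV_\ell$ has only scalar endomorphisms, $\Pi(z)(v\ot u_1\cdots u_\ell)=y\ot v$ for a fixed $y\in\tilde S$.

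Next extend $u_0$ to a local section $u(z)$ of the line, and consider $\Pi(z)(u(z)\ot u_1\cdots u_{\ell-1}v)$. All factors but the last act inside the line, and $R(z,x_{\ell-1})$ vanishes there at $z=x_0$. The last factor has a simple pole at $x_0$ with residue the identity. So the value at $x_0$ is $y'\ot v$, with $y'$ independent of $v$. Taking $v=u_0$ shows that $y=y'$. The difference of the two tensors is therefore in $\Ker\Pi(x_0)$.
\end{proof}

Call a two-sided ideal of $\bS$ \emph{large} if it contains $S_{m,d}$ for all $m$ and all $d\gg0$.

\begin{fact}\label{large}
Let $n\geq2$. An ideal $I$ whose preimage is large for infinitely many subchains is large.
\end{fact}
\begin{proof}
We use induction on $n$. First we show that the image of $I$ for any quotient chain $\bV''$ is large. After discarding finitely many of the given subchains, all components of the composites $\bV'\to\bV''$ are non-zero. Note that $\chi(\cV',\cV'')=1$. If $n'>n''$, the composites are surjective by \ref{farey}. If $n'=n''=1$, all but finitely many are surjective on the fibres at the $x_m$. If $n'<n''$, they are subchains of $\bV''$ and induction applies. In each case the image is large.

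Now fix one of the given subchains. By \eqref{quot}, $S_{m,d}\subset I+V'_mS_{m+1,d-1}$ for all $m$ and $d\gg0$. Iterate this until the product of the factors $V'_l$ lies in $I$.
\end{proof}

\begin{fact}\label{pi}
If $K=\overline{\mathbb F}_p$, then $S$ is a noetherian PI algebra.
\end{fact}
\begin{proof}
Under the identifications $V_m=V$, $m\in\Z$, the periodicity $V_m\cong V_{m+\ell}$ becomes an operator $g$ on $V$. Up to a scalar it does not depend on $m$, since isomorphisms of stable bundles are unique up to scalars. It has finite order, say $s$. For a line, scale the $u_m\in V$ so that $u_{m+\ell}=g(u_m)$. Then \ref{comm} reads $vu_{m+1}\cdots u_{m+\ell}=u_m\cdots u_{m+\ell-1}g(v)$. The elements $w_m=u_m\cdots u_{m+s\ell-1}$ therefore satisfy
$$vw_{m+1}=w_mv,\qquad w_{m+s\ell}=w_m.$$
So the span $W$ of these elements, over all lines, is commutative, and $VW=WV$. By \ref{large} and induction on $n$, the ideal $WS=SW$ has finite codimension. Hence $S$ is a finite module on both sides over the commutative algebra $K[W]$.
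\end{proof}

\begin{thm}\label{reg}
Let $K$ have characteristic $0$ and $\tau$ infinite order. Then $S$ is a Koszul algebra with Hilbert series $(1-t)^{-n}$, a noetherian domain and a maximal order. The homology of its Koszul complex is the line $\Lambda^{n*}$. A generator of $\Lambda^n$ is a non-degenerate tensor in $V\ot\Lambda^{n-1}$.
\end{thm}
\begin{proof}
The data are defined over a finitely generated subring $B\subset K$, which embeds in $\C$. So the Hilbert series is $(1-t)^{-n}$ by the Example and \cite[Theorem 1.1]{CKS}. Localize $B$ so that in all fibres $E$ is smooth, $\cV$ is stable and $2\tau\ne0$. Then $R$ is defined over $B$. Choose a valuation ring $O$ of $K$ containing $B$, with residue field $\overline{\mathbb F}_p$. We get an algebra $S_O$ with special fibre $\bar S$.

By semicontinuity and \ref{koszul}, $\bar S$ has the same Hilbert series as $S$, and is Koszul of global dimension $n$. In particular the components of $S_O$ are free. Stafford and Zhang \cite{SZ} proved that a connected graded noetherian PI algebra of finite global dimension is an Auslander regular Cohen--Macaulay domain. By \ref{pi} this applies to $\bar S$.

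It follows that $S$ is a domain. It is Koszul by semicontinuity in the bar complex. Reduction of graded one-sided ideals preserves inclusions and Hilbert series, so $S$ is noetherian.

Let $M\ne0$ be a finite graded $S$-module, and let $M_O$ be generated by finitely many homogeneous generators of $M$. By Nakayama's lemma a finite free resolution of its reduction $\bar M$ lifts to $M_O$. So the Hilbert function of $\Ext^i(M,S)$ is bounded by that of $\Ext^i(\bar M,\bar S)$. Thus $\Ext^i(M,S)$ vanishes for $i<n-\GK M$, and it has Gelfand--Kirillov dimension at most $n-i$. If $M$ has Hilbert series $q(t)/(1-t)^n$, the alternating sum of the Hilbert series of these groups is $q(t^{-1})/(1-t)^n$. Comparing poles at $t=1$ shows that $\Ext^{n-\GK M}(M,S)\neq0$.

So $S$ is Auslander regular and Cohen--Macaulay; by \cite{Le} it suffices to test graded modules. A connected graded noetherian algebra with these properties is a maximal order \cite{St}. Taking $M=K$ shows that $\Ext_S(K,S)$ is one-dimensional and lies in degree $n$. For a Koszul algebra of finite global dimension this means that $S^!$ is Frobenius \cite[Proposition 5.10]{Sm}, which gives the last assertion.
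\end{proof}

\section{The homological determinant}\label{sdet}
From now on $S=Q_{n,k}(\mathsf E,\tau)$ and $\tau$ has infinite order. Put
$$c=\gcd(n,\delta-1)=\gcd(n,k+1),\qquad r=n/c.$$
We first present $S$ as an algebra of quantum $r\times r$ matrices.

\begin{fact}\label{rtt}
There are an elliptic curve $X$, stable bundles $\cA,\cB$ of rank $r$ on $X$ with $\deg\cB-\deg\cA=c$, a line bundle $N\in\Pic^0X$ of infinite order, and an isomorphism $V^*\cong\Hom(\cA,\cB)$, with the following property. If $T\in\Hom(\cA,\cB)\ot V$ is the canonical element, the relations of $S$ are spanned by the entries of
\begin{equation}\label{RTT}
R_{\cB,\cB\ot N}(\lambda,\mu)\,T_1(\lambda)T_2(\mu)=T_1(\mu)T_2(\lambda)\,R_{\cA,\cA\ot N}(\lambda,\mu),\qquad\lambda\neq\mu.
\end{equation}
\end{fact}
\begin{proof}
Let $X\cong E$ be the moduli space of the stable bundles $\cU_\lambda$ of type $(r,(\delta-1)/c)$ on $E$. The functor $\Phi$ with fibres $\mathrm{RHom}(\cU_\lambda,-)$ is an equivalence $D^b(E)\to D^b(X)$, see \cite{Br}. Since $\chi(\cU_\lambda,\cV_m)=r$, the objects $\cA_m=\Phi\cV_m$ and $\cB_m=\Phi\cO_{x_m}$ are stable bundles of rank $r$. Their fibres are $\Hom(\cU_\lambda,\cV_m)$ and $(\cU_\lambda)^*_{x_m}$. We have $\Hom(\cA_m,\cB_m)=V_m^*$, so their degrees differ by $c$. The canonical element sends $f$ to its value $f_{x_m}$.

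Comparing determinants gives $\Theta\cU_\lambda\cong\cU_\lambda$. So $\Phi$ turns $\Theta^{-1}$ into tensoring with a line bundle $N$. With $\cA=\cA_0$ and $\cB=\cB_0$ we get $\cA_m\cong\cA\ot N^m$ and $\cB_m\cong\cB\ot N^m$, compatibly with $V_m=V$. The class $[\cO_{x_1}]-[\cO_{x_0}]\in K_0(E)$ has infinite order and lies in the radical of the Euler form. Hence $N$ has degree $0$ and infinite order.

The complex $\mathrm{RHom}(\cU_\lambda,\cU_\mu)$ on $X\times X$ is a line bundle on the diagonal, placed in degree one, because $\Phi$ is an equivalence. It is represented by the residue map $\Hom(\cU_\lambda,\cU_\mu(y))\to(\cU_\lambda^*\ot\cU_\mu)_y$, whose inverse is $R_{\cU_\lambda,\cU_\mu}(\cdot,y)$. So $R_{\cU_\lambda,\cU_\mu}$ has a simple pole along $\lambda=\mu$. The residue there is regular in $x$ and $y$, hence a non-zero constant times the flip $\mathsf P$. Scale the differential on $X$ to make this constant $1$.

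Let $f\in\Hom(\cU_\lambda,\cV_0)$ and $f'\in\Hom(\cU_\mu,\cV_1)$. Comparing residues along $x=y$, we can write
\begin{equation}\label{three}
R_{\cV_0,\cV_1}(x,y)(f_x\ot f'_y)=(f_y\ot f'_x)R_{\cU_\lambda,\cU_\mu}(x,y)-\sum(g_y\ot g'_x)\mathsf P
\end{equation}
with $\sum g\ot g'\in\Hom(\cU_\mu,\cV_0)\ot\Hom(\cU_\lambda,\cV_1)$. The left side is regular in $\lambda$ and $\mu$. So the map $f\ot f'\mapsto\sum g\ot g'$ has only a simple pole along $\lambda=\mu$, with residue the identity. It is therefore $R_{\cA_0,\cA_1}(\lambda,\mu)$. By the same uniqueness, the transpose of $R_{\cU_\lambda,\cU_\mu}(x_1,x_0)\mathsf P$ is $R_{\cB_0,\cB_1}(\lambda,\mu)$.

At $(x,y)=(x_1,x_0)$ the right side of \eqref{three} is thus the difference of the two sides of \eqref{RTT}, applied to $f\ot f'$. The values of the left side span $\Rel_0$. Indeed, since $\Phi$ is faithful, the images of the $f_{x_1}$ and of the $f'_{x_0}$ span the respective fibres.
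\end{proof}

Define $\hbar\in X$ by $N^r\cong\cP_\hbar$. Then $(\cA\ot N^m)$ and $(\cB\ot N^m)$ are chains on $X$ with step $\hbar$. Form the spaces $\Lambda^j$ of these chains at the points $\lambda,\lambda+\hbar,\dots,\lambda+(j-1)\hbar$. By Theorem \ref{reg} they are the fibres of bundles $\Lambda^j\cA$, $\Lambda^j\cB$ of rank $\binom rj$. By \eqref{RTT}, the product $T_1(\lambda)\cdots T_j(\lambda+(j-1)\hbar)$ restricts to a map
$$\Lambda^jT:\Lambda^j\cA\longrightarrow\Lambda^j\cB\ot S_j.$$
If a translation changes $\cA$ by a line bundle $N_1$, it changes both $\Lambda^r\cA$ and $\det\cA$ by $N_1^r$. So these two line bundles have the same degree, and likewise for $\cB$. Hence $\cD=(\Lambda^r\cA)^{-1}\ot\Lambda^r\cB$ has degree $c$.

\smallskip
\noindent{\sc Definition.} The \emph{homological determinant} is $D=\Lambda^rT\in H^0(X,\cD)\ot S_r$. Its coordinates in a basis of $H^0(X,\cD)$ are denoted by $D_1,\dots,D_c$.

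\smallskip
We need to know how a point moves through $\Lambda^r\cA$. Write $y_j=\lambda+(j-1)\hbar$. Let $\Pi(\mu)$ move $\mu$ to the right through $y_1,\dots,y_r$, and let $\Pi'(\mu)$ move it to the left. By \ref{ybe} both respect $\Lambda^r\cA$.

\begin{fact}\label{scalar}
On $\Lambda^r\cA$, the operators $\Pi$ and $\Pi'$ are scalars. Their divisors on $X\times X$ are $\{\mu=y_{r+1}\}-\{\mu=y_r\}$ and $\{\lambda=\mu+\hbar\}-\{\lambda=\mu\}$ respectively.
\end{fact}
\begin{proof}
The residue of $\Pi$ at $y_j$, $j<r$, vanishes because $R(y_j,y_{j+1})$ kills relations. The image of $\Pi(y_{r+1})$ lies in $\Lambda^{r+1}\cA=0$. So for fixed $\lambda$, $\Pi$ is a map from $\cA$ to $\cA\ot N^r([y_r]-[y_{r+1}])\cong\cA$. It is non-zero, so it is a non-zero scalar. The claim for $\Pi'$ follows from \eqref{div}.
\end{proof}

\begin{thm}\label{det}
The determinant $D$ is non-zero, and $D_1,\dots,D_c$ are central in $S$. There is a regular matrix $\hat T(\lambda)$, whose entries span the same space as those of $\Lambda^{r-1}T(\lambda+\hbar)$, such that
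$$T(\lambda)\hat T(\lambda)=D(\lambda)=\hat T(\lambda)T(\lambda).$$
\end{thm}
\begin{proof}
Let $\cG_d$ be the kernel of the left multiplication $T:\cA\ot S_d\to\cB\ot S_{d+1}$. Take $N_0\in\Pic^0X$ of order $r$, and isomorphisms $\cA\cong\cA\ot N_0$, $\cB\cong\cB\ot N_0$. Conjugating $T$ by them preserves \eqref{RTT} and so defines an automorphism of $S$. Hence $\cG_d\cong\cG_d\ot N_0$. Taking determinants, we see that $r$ divides $\rk\cG_d$.

Let $K$ be an algebraic closure of $\C(X)$. The generic fibres of the $\cG_d$ form a graded right submodule $\cG\subset(S\ot K)^r$. By Theorem \ref{reg} it has a finite free resolution. So its Hilbert series is $q(t)/(1-t)^n$, where $q(1)$ is its rank. We have just seen that $q\in r\Z[t]$. The rank is less than $r$, since $T\neq0$. Thus $\cG=0$, and $T$ is injective at the generic point. The product $T_1(y_1)\cdots T_r(y_r)$ is then injective there too, and $D\neq0$.

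Let $s_\cA,s_\cB$ be the scalars $\Pi$ of \ref{scalar} for the two chains. They are sections of one line bundle, built from $N$ alone, and they have the same divisor. So $s_\cA=\epsilon s_\cB$ for a constant $\epsilon$. Repeated use of \eqref{RTT} gives $s_\cB T(\mu)D(\lambda)=s_\cA D(\lambda)T(\mu)$. Therefore $vD=\epsilon Dv$ for all $v\in V$.

It remains to see that $\epsilon=1$. Commuting a non-zero $D_j$ with itself gives $\epsilon^r=1$. Our constructions depend continuously on $\tau$, and the points of infinite order form a connected set. So $\epsilon$ does not depend on $\tau$. As $\tau\to0$, the quadratic relations tend to those of the polynomial ring \cite[\S1.2]{CKS}. The same then holds in all degrees, since the Hilbert series agree. A limit of the lines $\C D_j$ gives a non-zero polynomial $f$ with $vf=\epsilon fv$. Hence $\epsilon=1$.

By Theorem \ref{reg}, $\Lambda^r\cA$ is spanned by a non-degenerate tensor in $\cA_\lambda\ot(\Lambda^{r-1}\cA)_{\lambda+\hbar}$, and likewise for $\cB$. Contracting $\Lambda^{r-1}T(\lambda+\hbar)$ with the first tensor and the inverse of the second gives $\hat T$ with $T\hat T=D$. Then $T(\hat TT-D)=0$, whence $\hat TT=D$.
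\end{proof}

\section{The translation functors}\label{strans}
Let $K$ be a field containing $\C$. A \emph{module of level $j$} is a $K$-vector space $M$ with a solution $T\in\Hom(\cA,\cB\ot N^j)\ot\End M$ of the relations \eqref{RTT} for the pair $(\cA,\cB\ot N^j)$. Fix $a\in X$ with $ca=\hbar$. Pull-back under translation by $ja$, followed by tensoring with a suitable line bundle, turns this pair into $(\cA,\cB)$. So a module of any level is a left $S$-module, and Theorem \ref{det} applies to it. We say that $M$ \emph{has determinant $\chi$} if $D$ acts as a non-zero scalar section $\chi$. The zeros of $\chi$ are assumed to lie in $X(K)$.

\begin{fact}\label{trans}
Let $M\neq0$ have level $j$ and determinant $\chi$, and let $\chi(\zeta)=0$. Put $M'=\Ker T(\zeta)\subset\cA_\zeta\ot M$.
\begin{enumerate}
\item The restriction $T'(\lambda)$ of $T(\lambda)R(\lambda,\zeta)$ makes $M'$ a module of level $j+1$. Its determinant is $\chi$ times the scalar $\Pi'(\zeta)$ of \ref{scalar}, and has divisor $\dv\chi-[\zeta]+[\zeta+\hbar]$.
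\item If $\chi(\zeta+\hbar)\neq0$, then $M'\neq0$.
\item If $\zeta$ is a simple zero, the functor $M\mapsto M'$ preserves surjections.
\end{enumerate}
\end{fact}
\begin{proof}
Here $R=R_{\cA,\cA\ot N}$, and a basis of $N_\zeta$ is chosen. Apply \eqref{RTT} with $\mu=\zeta$ to $\cA_\lambda\ot M'$. The left side vanishes, so $T_2(\lambda)R(\lambda,\zeta)$ takes values in $\Ker T_1(\zeta)$. Its residue at $\lambda=\zeta$ is $T_2(\zeta)$, which is zero on $M'$. So $T'$ is well defined and regular.

By \ref{ybe}, $R(\lambda,\zeta)$ solves \eqref{RTT} for the pair $(\cA,\cA\ot N)$, with coefficients in $\End\cA_\zeta$. Its determinant is $\Pi'(\zeta)$. A product of two solutions with commuting coefficients is a solution, and the determinants multiply. This proves (1).

We have $\im\hat T(\zeta)\subset M'$. If $\hat T(\zeta)$ is zero on $M$, so is $\Lambda^{r-1}T(\zeta+\hbar)$. Then so is $D(\zeta+\hbar)$, because $\Lambda^r\subset\Lambda^{r-1}\ot\Lambda^1$. This proves (2). At a simple zero $M'=\im\hat T(\zeta)$ by \eqref{mf}, which gives (3).
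\end{proof}

For the rest of this section, $M\neq0$ has a determinant whose zeros $\zeta_1,\dots,\zeta_c$ are \emph{non-resonant}: $\zeta_i-\zeta_j\notin\Z\hbar$ for $i\neq j$. Let $w\in\mathbb N^c$ and $p=\sum w_i$. Move each zero $\zeta_i$ exactly $w_i$ times, in some order. This means taking kernels at distinct points $y_1,\dots,y_p$, and it gives a non-zero module
$$M_w\subset\cA_{y_p}\ot\dots\ot\cA_{y_1}\ot M.$$
Its matrix is the restriction of $T(\lambda)\Pi(\lambda)$, where now $\Pi(\lambda)$ moves $\lambda$ through $y_p,\dots,y_1$.

For $p=2$, the module is the common kernel of $T(y_1)$ and $T(y_2)R(y_2,y_1)$. If $y_2-y_1\notin\Z\hbar$, then by \ref{ybe} the invertible operator $R(y_2,y_1)$ identifies it with the module obtained in the other order. So the order of the moves is immaterial, up to an invertible operator on the factors $\cA_{y_j}$. If $y_2=y_1+\hbar$, then $T(y_2)$ is invertible, so $R(y_2,y_1)$ kills the module.

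Let $\Sigma_w$ be the smallest subspace such that $M_w\subset\Sigma_w\ot M$.

\begin{fact}\label{sigma}
The space $\Sigma_w$ depends only on the points $y_1,\dots,y_p$, not on $M$. Its dimension is $\sigma(w)=\prod_i\binom{w_i+r-1}{r-1}$.
\end{fact}
\begin{proof}
For general $\lambda$ the operator $T(\lambda)$ is invertible. Hence $\Pi(\lambda)$ maps $\cA_\lambda\ot\Sigma_w$ into $\Sigma_w\ot\cA_\lambda$. Take the residue at $\lambda=y_1$ and contract the last factor. We find that $\Sigma_w$ contains the space obtained from $\cA_{y_1}\ot\Sigma'$ by moving $y_1$ through $y_p,\dots,y_2$. Here $\Sigma'$ is the corresponding space for the module $\Ker T(y_1)$ and the points $y_2,\dots,y_p$. By induction $\Sigma_w$ contains the image of the product $G$ of $R$-matrices which reverses the order of $y_1,\dots,y_p$.

Order the moves so that those of each $\zeta_i$ are consecutive. Then $G$ is $\bigotimes_iG_{w_i}$ times invertible factors. By \eqref{rankG} and Theorem \ref{reg}, applied to the chain of $\cA$, its rank is at least $\sigma(w)$.

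On the other hand, $\Sigma_w$ is killed by $R(y+\hbar,y)$ for all neighbouring points $y+\hbar,y$. Up to sign, the transposes of these operators are those which define the relations of the chain $(\cA^*\ot N^{-m})$, with step $-\hbar$. So $\dim\Sigma_w\leq\sigma(w)$ by \ref{koszul}, and $\Sigma_w=\im G$.
\end{proof}

Every $\varphi\in\Sigma_w^*$ defines a linear map $\bar\varphi:M_w\to M$. By the definition of $\Sigma_w$, $\bar\varphi=0$ only for $\varphi=0$. Let $W^d_w(M)\subset\Hom_K(M_w,M)$ be the span of the maps $s\bar\varphi$ with $s\in S_d$. The following estimate is the main step of the proof.

\begin{fact}\label{folner}
For fixed $d$, the ratio $\dim W^d_w(M)/\sigma(w)$ tends to $1$ as all $w_i\to\infty$.
\end{fact}
\begin{proof}
For $d=0$ the ratio is $1$. Write $W=W^d_w(M)$ and $W^+=W^{d+1}_w(M)$. Composition with $T$ is a map of vector bundles on $X_K$,
$$T:\cA\ot W\longrightarrow\cB\ot W^+,$$
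where we omit the twist of $\cB$ by the level. It is injective at the general point. In particular $\dim W^+\geq\dim W$, so all the ratios are at least $1$, for every non-zero module with non-resonant zeros.

Let $M^i=\Ker T(\zeta_i)$ and let $e_i$ be the $i$-th unit vector. We may move $\zeta_i$ first, so $M_w=(M^i)_{w-e_i}$. By \ref{trans}(1), the generators act on $M^i\subset\cA_{\zeta_i}\ot M$ through elements of $\End\cA_{\zeta_i}\ot S_1$. Consequently
$$W^d_{w-e_i}(M^i)\subset\cA_{\zeta_i}\ot W.$$
This subspace is killed by $T(\zeta_i)$ and has dimension at least $\sigma(w-e_i)$.

The saturation $\cN$ of the image of $T$ therefore satisfies
$$\rk\cN=r\dim W,\qquad\deg\cN\geq\deg\cA\cdot\dim W+\sum_i\sigma(w-e_i).$$
The entries of $T$ span $W^+$, so $(W^+)^*$ embeds in $\Hom(\cN,\cB)$. Since $\End\cB=K$, the space $H=\Hom(\cB,\cN)$ is a subspace of $W^+$ with $\cB\ot H\subset\cN$. So $\dim H\leq\dim W$. The Riemann--Roch theorem and Serre duality now give
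$$\dim W^+\leq\dim H+\chi(\cN,\cB)\leq\dim W+r\sum_{i=1}^c\bigl(\dim W-\sigma(w-e_i)\bigr).$$
As $\sigma(w-e_i)/\sigma(w)\to1$, the claim follows by induction on $d$.
\end{proof}

\section{The centre}\label{scentre}
Let $Z$ be the centre of $S$, let $C=\C[D_1,\dots,D_c]\subset Z$, and let $F$ be the field of fractions of $C$. Put $S_F=S\ot_CF$. For a field $K\supset F$, the module $S_F\ot_FK$ has determinant $D$. We take $K$ large enough to contain its zeros $\zeta=(\zeta_1,\dots,\zeta_c)$.

The ordered zeros of sections of $\cD$ form a translate $A\subset X^c$ of the abelian variety $A_0=\{\xi:\sum\xi_i=0\}$. The map $\pi:A\to|\cD|$ is the quotient by $\mathfrak S_c$. Moving the $i$-th zero $w_i$ times, and returning to level $0$, translates $A$ by
$$t_w=\Bigl(\bigl(cw_i-\textstyle\sum_jw_j\bigr)a\Bigr)_{i}\in A_0.$$
The points $t_w$ with $w_1>\dots>w_c=0$ are Zariski dense in $A_0$. Indeed, they form the image of $(\Z_{>0}\,a)^{c-1}$ under an isogeny $X^{c-1}\to A_0$, and $a$ has infinite order.

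\begin{fact}\label{indep}
The elements $D_1,\dots,D_c$ are algebraically independent.
\end{fact}
\begin{proof}
Number the zeros so that $\zeta_j-\zeta_i\in\Z_{>0}\hbar$ implies $j<i$. Let $w_1>\dots>w_c=0$. Starting from $S_F\ot_FK$, move $\zeta_1$ exactly $w_1$ times, then $\zeta_2$ exactly $w_2$ times, and so on. No move lands on another zero. By \ref{trans}(2) we obtain a non-zero $S$-module whose determinant has the zeros $\zeta+t_w$. A homogeneous relation among the $D_j$ thus vanishes on a dense subset of $|\cD|_K$, and is trivial.
\end{proof}

In particular $\zeta$ is the generic point of $A$, and it is non-resonant. Let $S^{(r)}=\bigoplus_dS_{rd}$.

\begin{fact}\label{generic}
The algebra $S_F$ is simple, and $Z\cap S^{(r)}\subset F$.
\end{fact}
\begin{proof}
Let $M=S_F\ot_FK$ and $0\neq x\in S^{(r)}$. Since $S$ is a domain, $x$ acts injectively on $M$. Since $D_1$ acts as a non-zero scalar, $W^d_w\subset W^{d+r}_w$. So for some $d$ independent of $w$, both $W^0_w$ and $xW^0_w$ are subspaces of $W^d_w$ of dimension $\sigma(w)$. By \ref{folner} they meet when all $w_i$ are large:
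$$x\bar\varphi=\bar\psi,\qquad\varphi,\psi\in\Sigma_w^*\setminus\{0\}.$$
Let $K'\supset K$ be a field, and let $\bar M$ be a non-zero quotient of $M\ot_KK'$ on which $x$ acts as a scalar $\alpha\in K'$. By \ref{trans}(3) the same relation holds for $\bar M$. By \ref{sigma}, applied to $\bar M$, we get $\alpha\varphi=\psi$. So $\alpha$ is non-zero and does not depend on $\bar M$.

Every non-zero ideal $I$ of $S$ contains such an $x$. To see this, intersect its images under the automorphisms $v\mapsto\omega v$, $\omega^r=1$. The intersection is non-zero and $\Z/r$-graded, and we take the $r$-th power of a non-zero homogeneous element. If $IS_F\neq S_F$, the module $\bar M=(S_F/IS_F)\ot_FK$ gives $\alpha=0$, a contradiction. So $S_F$ is simple, and its centre $Z_F$ is a field.

Now let $x\in Z\cap S^{(r)}$ be non-zero, and let $K'$ be a large algebraically closed field. For each $F$-embedding $\iota:Z_F\to K'$, the module $\bar M=S_F\ot_{Z_F}K'$ gives $\alpha=\iota(x)$. Thus $\iota(x)$ does not depend on $\iota$, and $x\in F$.
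\end{proof}

It remains to remove denominators and to treat the other degrees.

\begin{fact}\label{integral}
We have $S\cap F=C$.
\end{fact}
\begin{proof}
For $c=1$ this follows from the grading. Let $c\geq2$, and let $K$ be the Galois extension of $F$ generated by $\zeta$.

Since $S$ is a noetherian maximal order, its reflexive fractional ideals form a free abelian group on the reflexive primes \cite{MR}. For such a prime, let $\nu(x)$ be its exponent in the reflexive hull of $SxS$, where $0\neq x\in S_F$. Then $x\in S$ if and only if all $\nu(x)\geq0$. On $F$, the function $\nu$ is a discrete valuation, which we may assume non-trivial.

Extend this valuation to $K$, with valuation ring $O$ and uniformizer $\varpi$. On the algebra $(O\cap F)S$ we have $\nu\geq0$. Tensor it with $O$ over $O\cap F$, and divide by the intersection of the multiples of the powers of $\varpi$. The result is a non-zero $S\ot O$-module which is torsion-free and $\varpi$-adically separated. Call such a module a \emph{lattice}. A scalar which preserves a lattice lies in $O$.

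The functor of \ref{trans} takes lattices to lattices, if we use the $O$-points $\zeta_i$ of $X$ and integral bases of the fibres. Indeed, the coefficients of $T'$ are $\C$-linear combinations of the operators $T(\lambda)R(\lambda,\zeta_i)$ for general $\lambda\in X(\C)$, and these are integral. Let $\chi_w$ be the determinant of the $S$-module obtained by the moves $w$. By the description of the divisor in \ref{scalar}, the least valuation $\nu_0$ of its coordinates is the same as for $D$.

Let $f\in S\cap F$ be non-zero and homogeneous, of degree $b$ in the $D_j$. Put $\Delta=\pi^*\dv f$. For $\xi\in A(K)$, let $\nu_\xi(\Delta)$ be the valuation of the value at $\xi$ of an equation of $\Delta$ near the specialization of $\xi$. Since $f$ acts on a lattice as the scalar $f(\chi_w)$,
$$0\leq\nu(f(\chi_w))=b\nu_0+\nu_\zeta(t_w^*\Delta).$$
This holds for each of the $c!$ orderings of the zeros. Let $g_w\in F$ be homogeneous with divisor $\pi_*t_w^*\Delta$; its degree is $c!\,b$. The sum of the $c!$ inequalities says that $\nu(g_w)\geq0$. Hence every $g_w$ lies in the finite-dimensional space $S_{r\,c!\,b}\cap F$. The poles of all the $g_w$ therefore lie on one hypersurface $Y\subset|\cD|$.

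Suppose that $f\notin C$, so that $\Delta$ has a polar component $\Delta_1$. Consider the following conditions on $t\in A_0$: the divisor $\pi(\Delta_1-t)$ differs from $\pi(\Delta_2-t)$ for every component $\Delta_2$ of zeros of $\Delta$, and it is not contained in $Y$. Both conditions are open. The first holds at $t=0$, and the second holds for general $t$. So both hold for some $t_w$. Then $g_w$ has a pole outside $Y$, a contradiction.
\end{proof}

By \ref{generic} and \ref{integral}, $Z\cap S^{(r)}=C$. Finally let $0\neq y\in Z_d$. For $y'\in Z_d$ we have $y'/y=y'y^{r-1}/y^r\in F$. Since $C$ is factorial, there is a smallest cyclic $C$-submodule of $yF$ containing $Z_d$. Its generator $y_0$ is homogeneous and unique up to a scalar, and $\deg y_0\equiv d\pmod r$. The operators $\alpha,\beta$ of the Example in \S\ref{sR} extend to automorphisms of $S$. They preserve $C$ and $Z_d$, hence the line $\C y_0$. So their commutator fixes $y_0$. But this commutator acts on $V$ as a primitive $n$-th root of unity. Thus $n$ divides $\deg y_0$, and $r$ divides $d$. This shows that $Z=C$.

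A central element of the division ring of fractions of $S$ has a non-zero two-sided ideal of denominators. By \ref{generic} this ideal meets $C$, so the element lies in $F$. We have proved the following.

\begin{thm}\label{main}
Let $n>k\geq1$ be coprime, let $c=\gcd(n,k+1)$, and let $\tau$ be any point of infinite order on a complex elliptic curve $\mathsf E$. Then the coordinates $D_1,\dots,D_c$ of the homological determinant are algebraically independent elements of degree $n/c$, and the centre of $Q_{n,k}(\mathsf E,\tau)$ is $\C[D_1,\dots,D_c]$. Every non-zero two-sided ideal contains a non-zero central element, and the centre of the division ring of fractions is $\C(D_1,\dots,D_c)$.
\end{thm}

\end{document}
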